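# STABILITY, GENERICITY, AND THE GENERIC PACKET CONJECTURE

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a quasisplit reductive group over a $p$-adic field. Shahidi conjectured that each tempered $L$-packet of $G$ has a generic member. We deduce the existence of generic members from stability. A supercuspidal representation with stable character is generic, and every stable packet of supercuspidal representations has a generic member for each Whittaker datum. Every irreducible representation has the same character on the very stable Bernstein center as a generic one. Shahidi's conjecture follows for any system of stable packets compatible with cuspidal support. Exceptional groups and wildly ramified representations are allowed; only ramified odd unitary factors at $p=2$ are left out. The proof rests on a congruence between the Whittaker multiplicity and the formal degree, modulo large primes dividing $q-1$.

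---

Let $G$ be a quasisplit connected reductive group over a $p$-adic field $F$, and let $\pi$ be a supercuspidal representation of $G(F)$. Average the character of $\pi$ over each elliptic stable conjugacy class. We show that if this average is a combination of supercuspidal characters, then one of them is generic. No Langlands parameter and no construction of $\pi$ is used.

The motivation is Conjecture 9.4 of Shahidi [Sh]. For $\mathrm U(3)$, Flicker [F] obtains a generic member by applying Rodier's theorem, and its twisted analogue, to a character identity with $\mathrm{GL}(3)$. For a group such as $E_8$ there is no such identity, and for small $p$ there is no list of supercuspidal representations either. We replace the comparison with $\mathrm{GL}(n)$ by a comparison of two coefficients of a single germ expansion. These are the coefficient of the regular orbit, which counts Whittaker models, and that of the zero orbit, which is a formal degree and so cannot vanish.

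Section 1 states the main theorem and the congruence. Section 2 draws the consequences for packets. Section 3 discusses earlier work and says what is not proved. Section 4 proves the congruence. Section 5 lifts supercuspidal representations to an unramified extension where the congruence is not vacuous, and Section 6 descends from there. The Appendix, Section 7, proves the identities on finite Lie algebras used in Section 4.

## 1. Stable averages and Whittaker models

Let $F/\mathbb Q_p$ be finite, with ring of integers $R$, uniformizer $\varpi$ and residue field $\mathbb F_q$. We assume throughout:

$(*)$ *If $p=2$, the relative root system of $G$ over the maximal unramified extension $F^{ur}$ is reduced.*

This excludes only ramified odd unitary factors at $p=2$. The condition passes to Levi subgroups, to the simply connected cover $G_{sc}$ of the derived group, and to unramified extensions of $F$.

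Fix any generic character $\psi$ of $U(F)$, where $U$ is the unipotent radical of a Borel subgroup. A *virtual character* is a finite complex combination $\Theta=\sum a_\pi\chi_\pi$ of irreducible characters. It is *integral* if the $a_\pi$ are integers. It is *stable* if it is constant on each strongly regular stable conjugacy class. Put
$$\mathrm{Wh}(\Theta)=\sum a_\pi\dim\mathrm{Hom}_{U(F)}(\pi,\psi).$$

By an *elliptic* element we mean a strongly regular one whose centralizer is compact modulo the center. For elliptic $g$, let $\Theta^{st}(g)$ be the mean of $\Theta$ over the conjugacy classes in the stable class of $g$.

**Theorem 1.** *Let $\pi$ be an irreducible supercuspidal representation of $G(F)$. Suppose that $\chi_\pi^{st}$ is the restriction to the elliptic set of a linear combination $\Theta$ of supercuspidal characters. Then $\mathrm{Wh}(\Theta)\neq0$. In particular, a supercuspidal representation with stable character is $\psi$-generic.*

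When $G$ is simply connected, we give volume one to the pro-$p$ radical of an Iwahori subgroup. The formal degree $d(\pi)$ of a supercuspidal $\pi$ is then a positive rational number. We extend $d$ linearly.

**Theorem 2.** *There is a bound $\ell_0$, depending only on the absolute root system, with the following property. Let $G$ be simply connected, and let $\ell>\ell_0$ be a prime dividing $q-1$. Then $1/d(\pi)\in\mathbb Z_{(\ell)}$ for every supercuspidal $\pi$. Moreover, every stable $\mathbb Z_{(\ell)}$-combination $\Theta$ of supercuspidal characters satisfies*
$$\mathrm{Wh}(\Theta)\equiv d(\Theta)\pmod\ell .$$

For example, a depth zero packet of $\mathrm{SL}(2)$ with two members has $\mathrm{Wh}=1$ and $d=2/(q+1)$.

We recall what we need about elliptic characters. Fix a unitary central character. The elliptic inner product is
$$\langle\Theta,\Theta'\rangle=\sum_T|W(G(F),T)|^{-1}\int|\Delta(t)|\,\Theta(t)\overline{\Theta'(t)}\,dt .$$
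Here $T$ runs over the classes of elliptic maximal tori, $\Delta$ is the Weyl discriminant, and $T(F)$ modulo the center has volume one. The map $\Theta\mapsto\Theta^{st}$ is an orthogonal projection. We use three facts.

- The restrictions of virtual characters to the elliptic set have an orthogonal basis consisting of Arthur's elliptic tempered characters [A1]. The constituents of each basis element share one cuspidal support. Discrete series characters belong to the basis and have norm one.
- A combination of basis elements which is stable on the elliptic set is stable ([A2], Theorem 6.1).
- For semisimple $G$, the inner product of two integral virtual characters is an integer, being an Euler–Poincaré characteristic [SS].

**Lemma 1.** *There is an integer $A\ge1$, depending only on the absolute root system, such that for every irreducible $\pi$ the function $A\chi_\pi^{st}$ is the restriction of an integral virtual character.*

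*Proof.* Let $g$ be elliptic, with centralizer $T$. The conjugacy classes in its stable class are indexed by the image of $H^1(F,T_{sc})$ in $H^1(F,T)$. By Tate–Nakayama duality, $H^1(F,T_{sc})$ is the group of Galois coinvariants of the coroot lattice. Thus each $\lambda$ in the coroot lattice gives a class $g_\lambda$.

Let $V$ be an irreducible representation of the dual group with weights in the coroot lattice. Theorem 6.5.2 of Hansen–Kaletha–Weinstein [HKW], in the case $b=1$, says that
$$g\mapsto\sum_\lambda\dim V(\lambda)\,\chi_\pi(g_\lambda)$$
is the elliptic character of a virtual representation of finite length. That theorem rests on [FS] and does not assume a local Langlands correspondence.

Let $r$ be the order of the automorphism group of the root system. It kills $H^1(F,T_{sc})$. Apply the above, by linearity, to the virtual representation with Weyl invariant character
$$\prod_{\alpha}\bigl(1+e^{\alpha^\vee}+\dots+e^{(r-1)\alpha^\vee}\bigr),$$
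the product being over all roots. The coroots generate $H^1(F,T_{sc})$, so the weights are equidistributed in this group. Take $A$ to be the virtual dimension. $\square$

## 2. Generic members of packets

Let $\mathcal Z$ be the algebra of those $z$ in the Bernstein center for which $\sum a_\pi z(\pi)\chi_\pi$ is stable whenever $\sum a_\pi\chi_\pi$ is stable. It contains the very stable center. Hansen [Ha] shows that the latter contains all excursion operators.

**Theorem 3.** *For every irreducible representation $\pi$ of $G(F)$ there is a $\psi$-generic irreducible representation on which $\mathcal Z$ acts by the same character. In particular $\mathcal Z$ acts faithfully on the Gelfand–Graev representation.*

*Proof.* Among the irreducible representations with the same $\mathcal Z$-character as $\pi$, choose one whose cuspidal support $(M,\tau)$ has $\dim M$ minimal. Let $\mathcal V$ be the span of the elliptic basis elements of $M$ having the central character of $\tau$. If that character is not unitary, we twist the basis and the inner product by an unramified character. By Lemma 1 we may regard $\chi_\tau^{st}$ as an element of $\mathcal V$.

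Let $z\in\mathcal Z$, and let $\xi$ be an unramified character of $M(F)$. There is a diagonal operator $z_\xi$ on $\mathcal V$, with entries regular in $\xi$, such that
$$z\cdot\mathrm{Ind}(\Theta\xi)=\mathrm{Ind}((z_\xi\Theta)\xi).$$
If $\Theta$ is stable, so is this induced character. On the $G$-regular elliptic elements of $M$ it equals, up to a discriminant factor, the sum of the conjugates of $(z_\xi\Theta)\xi$ under $N_G(M)(F)/M(F)$. For a Zariski dense set of $\xi$ these conjugates have distinct central characters, and then $z_\xi\Theta$ is stable.

A diagonal operator which preserves the range of an orthogonal projection commutes with that projection. Hence $z_\xi$ commutes with stable averaging for these $\xi$, and so for all $\xi$.

Take $\xi=1$. We find that every constituent of $\chi_\tau^{st}$ induces to a representation with the $\mathcal Z$-character of $\pi$. By the minimality of $M$ all these constituents are supercuspidal. By Theorem 1 one of them is generic for the Whittaker datum of $M$ determined by $\psi$. The representation induced from it has a $\psi$-generic constituent, by Rodier's heredity theorem. $\square$

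Let $\Sigma$ be a nonempty finite set of discrete series representations with a common central character. Call $\Sigma$ a *stable packet* if there is a stable $\Theta_\Sigma=\sum_{\pi\in\Sigma}a_\pi\chi_\pi$, with all $a_\pi>0$, such that each $\chi_\pi^{st}$, $\pi\in\Sigma$, is a multiple of $\Theta_\Sigma$ on the elliptic set. The multiple is then $a_\pi/\langle\Theta_\Sigma,\Theta_\Sigma\rangle>0$.

The usual stability axiom for $L$-packets asks that the packet sums form a basis of the stable elliptic characters; compare [V3]. By orthogonality it makes each discrete $L$-packet a stable packet in our sense.

**Theorem 4.** (i) *A stable packet consisting of supercuspidal representations has a $\psi$-generic member.*

(ii) *Suppose that each unitary supercuspidal representation of each proper Levi subgroup lies in a stable packet. Then every stable packet $\Sigma$ of $G$ has a member with the same cuspidal support as a $\psi$-generic discrete series representation.*

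*Proof.* Part (i) is immediate from Theorem 1.

For (ii), choose a minimal standard Levi subgroup $M$ for which the Jacquet module of $\Theta_\Sigma$ is nonzero. If $M=G$, use (i). Otherwise this Jacquet module is a positive combination of supercuspidal characters of $M$. By Casselman's character formula it is stable, and so is its part with any given central character.

Let $\Theta'$ be a nonzero such part, twisted so as to be unitary. On the elliptic set $\Theta'=\Theta'^{\,st}$, and by hypothesis the right side is a positive combination of packet sums $\Theta_{\Sigma'}$. By orthogonality each $\Sigma'$ which occurs consists of constituents of $\Theta'$, hence of supercuspidal representations. By (i), some member of $\Sigma$ has cuspidal support $(M,\tau)$ with $\tau$ generic.

If $\tau$ is generic supercuspidal and $\mathrm{Ind}\,\tau$ has a square integrable subquotient, then its generic subquotient is square integrable ([HM], Section 2, with [HO]). This gives (ii). $\square$

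**Corollary.** *Suppose that the discrete series of $G$ and of its Levi subgroups are partitioned into stable packets, and that discrete series representations with the same cuspidal support lie in the same packet. Then Shahidi's conjecture holds for $G$: every tempered packet has a $\psi$-generic member, for every $\psi$.*

Here a tempered packet is the set of constituents of the representations induced from a discrete packet of a Levi subgroup. The Corollary follows from Theorem 4 and heredity. Its second hypothesis is expected of any local Langlands correspondence, since the cuspidal support should determine the semisimplified parameter, and a tempered parameter is determined by its semisimplification.

## 3. Earlier work and remaining questions

Rodier [R] identified the Whittaker multiplicity with a regular coefficient of the germ expansion. We use this in the generality of [MW] and, for $p=2$, of [V1].

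The deduction of generic members from twisted character identities appears for $\mathrm U(3)$ in [FGJR] and [F], and in general in Konno [Ko] and Varma [V2]. Those arguments start from a representation of a larger group which is already known to be generic. For classical groups see [A3] and [Mk]; the latter covers the unitary groups excluded by $(*)$. For $G_2$ see [GS], which uses theta correspondences. For explicitly constructed packets of tame groups, with $p$ large, see [DR] and [FKS].

Several of our tools are borrowed. Fu [Fu] and Hansen [Ha] used [HKW] to approximate stable averages, and Lemma 1 is an exact form of their device. Testing germ expansions on finite Lie algebras goes back to Barbasch and Moy [BM]. Tate cohomology was brought to base change by Treumann and Venkatesh [TV], and applied to Whittaker models of $\mathrm{GL}(n)$ in [DN]. Cotner and Feng [CF] pass to unramified extensions of large prime degree in order to gain torsion elements, and they construct the lifts of Yu's representations.

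Theorems 1, 2, 3 and 4(i) are unconditional, subject to $(*)$. The Corollary assumes that the packets exist, and we do not construct them. We also do not prove that the generic member is unique, nor any global multiplicity one statement.

## 4. The congruence

In this section $G$ is simply connected. Let $\varphi$ be the Frobenius of $F^{ur}/F$. Let $S_0$ be the maximal $F^{ur}$-split subtorus of a maximal $F$-torus in our Borel subgroup. Let $l$ be its dimension and $W$ its Weyl group over $F^{ur}$. Determinants are taken on $X_*(S_0)$.

Choose a $\varphi$-stable alcove in the apartment of $S_0$, having a $\varphi$-fixed special vertex $J_0$ whose reductive quotient has the nondivisible roots of $S_0$ as its roots. For a $\varphi$-stable face $J$ of this alcove, write $\dim J$ for the dimension of its $\varphi$-fixed part.

All lattices in $\mathfrak g=\mathrm{Lie}\,G(F)$ will be those attached to the *adjoint* group. Thus $\mathfrak g_J\supset\mathfrak g_J^+$ are the Lie algebras of the parahoric subgroup of $G_{ad}(F)$ and of its pro-unipotent radical. Their quotient is $\bar{\mathfrak g}_J(\mathbb F_q)$, where $\bar{\mathfrak g}_J$ is the Lie algebra of the reductive quotient $\bar G_J$. Let $W_J\subset W$ be the Weyl group of $\bar G_J$, and $\nu_J$ its number of positive roots. Isogenous groups have equally many points. So the parahoric subgroup $K_J$ of $G(F)$ has volume $|\bar G_J(\mathbb F_q)|\,q^{-\nu_J}$.

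Let $\Theta$ be a stable virtual character. It is invariant under $G_{ad}(F)$. Near zero, $\Theta\circ\exp$ is the Fourier transform of a combination $D=\sum c_{\mathcal O}\mu_{\mathcal O}$ of nilpotent orbital measures on $\mathfrak g^*$ [HC]. We use an additive character $\psi_F$ which is trivial on $\varpi R$ but not on $R$, and write $L^\perp$ for the annihilator of a lattice $L$.

Fix a large integer $m$. Let $\theta_J$ be the function on $\bar{\mathfrak g}_J(\mathbb F_q)$ obtained by averaging $Y\mapsto\Theta(\exp\varpi^mY)$ over cosets of $\mathfrak g_J^+$. Then
$$\theta_J(Y)=\sum_{X\in\bar{\mathfrak g}_J^*(\mathbb F_q)}D_J(X)\,\psi_F(X(Y)),$$
where $D_J(X)$ is the $D$-measure of $\varpi^{-m}(X+\mathfrak g_J^\perp)$.

A nilpotent element of $\mathfrak g^*$ vanishes on the Lie algebra of a Borel $F$-subgroup. Some apartment over $F^{ur}$ contains both $J$ and the chamber at infinity of that subgroup. So if the element lies in $(\mathfrak g_J^+)^\perp$, its reduction vanishes on a Borel subalgebra of $\bar{\mathfrak g}_J$. Hence $D_J$ is supported on nilpotent elements, in the sense of the Appendix.

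Suppose that $J=J_0$ and that the reduction is regular nilpotent. Then the element is nonzero on each negative simple root space over $F^{ur}$. By Galois conjugacy it is nonzero on each absolute one, so it is regular nilpotent. Now $G_{ad}(F)$ is transitive on the regular nilpotent elements. By Rodier's theorem, the regular part of $D$ is therefore $\mathrm{Wh}(\Theta)$ times a fixed measure. We conclude that, for every $q$,
$$b_m(\Theta):=\sum_{X\text{ regular nilpotent}}D_{J_0}(X)=C_m\mathrm{Wh}(\Theta),\tag{1}$$
with $C_m$ independent of $\Theta$.

Assume now that $q$ exceeds the number of roots. For $w\in W_J$, lift a maximal torus of type $w$ in $\bar G_J$ to an $R$-torus $S_w$ in the parahoric group scheme. Its centralizer $\mathfrak t_w$ in $\mathfrak g$ is a Cartan subalgebra, which is elliptic exactly when $\det(1-w\varphi)\ne0$.

In the adjoint group the simple roots of $S_w$ form a basis of its character lattice. With $(*)$, this shows that each root has nonzero differential modulo $p$. A vector space over $\mathbb F_q$ is not a union of $q$ proper subspaces. So there is $t_w\in\mathrm{Lie}\,S_w(R)$ on which every root takes a unit value. Put
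$$a(w)=\theta_J(t_w).$$
By Proposition 3(a) of the Appendix, this does not depend on the choice of $t_w$.

Put $\mathfrak t_w^+=\mathfrak t_w\cap\mathfrak g_J^+$. This is the lattice of positive depth in $\mathfrak t_w$, and it depends only on the torus. Under $S_w$, the lattice $\mathfrak g_J^+$ is the sum of $\mathfrak t_w^+$ and a lattice on which $\mathrm{ad}\,t_w$ is invertible. Let $G_J^+$ be the pro-unipotent radical of the adjoint parahoric subgroup, and $T_w^+$ the centralizer of $S_w$ in it. Successive approximation along the Moy–Prasad filtration shows that conjugation is a bijection
$$G_J^+/T_w^+\times(t_w+\mathfrak t_w^+)\longrightarrow t_w+\mathfrak g_J^+$$
whose Jacobian has constant absolute value. Thus
$$a(w)=\text{the mean of }\Theta(\exp\varpi^mH)\text{ over }H\in t_w+\mathfrak t_w^+.\tag{2}$$

Suppose that $w\in W_J$ and $w'\in W_{J'}$ are $\varphi$-conjugate in $W$. Then conjugation by some element of $G(F^{ur})$ is an $F$-isomorphism $S_w\to S_{w'}$, and an $F$-isomorphism of their centralizers. By (2) and stability, $a(w)=a(w')$. So $a$ is a $\varphi$-class function on $W$, independent of $J$.

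**Proposition 1.** *For stable $\Theta$ and large $m$,*
$$\mathrm{Wh}(\Theta)=\frac{q^{-m\dim U}}{|W|}\sum_{w\in W}\mathrm{sgn}(w)\,a(w).\tag{3}$$
*If moreover $\Theta$ is a combination of supercuspidal characters, then*
$$d(\Theta)=\frac1{|W|}\sum_{w\in W}\mathrm{sgn}(w)\,\frac{\det(1-w\varphi)}{\det(q-w\varphi)}\,a(w).\tag{4}$$

*Proof.* By (1) and Proposition 3(c),
$$C_m\mathrm{Wh}(\Theta)=|\bar G_{J_0}(\mathbb F_q)|\,q^{-\nu_{J_0}-l}\,\frac1{|W|}\sum_w\mathrm{sgn}(w)a(w).$$
Apply this to the character of the principal series induced from the trivial character. It is stable and has $\mathrm{Wh}=1$. By the induced character formula, $a(w)=|W^\varphi|\,q^{m\dim U}$ on the $\varphi$-class of $1$, and $a(w)=0$ elsewhere. That class has $|W|/|W^\varphi|$ elements. Hence
$$C_m=|\bar G_{J_0}(\mathbb F_q)|\,q^{m\dim U-\nu_{J_0}-l},\tag{5}$$
and (3) follows.

For (4), consider the Euler–Poincaré function on $\mathfrak g^*$,
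$$f_m=\sum_J(-1)^{\dim J}\,\mathrm{vol}(K_J)^{-1}\,\mathbf 1_{\varpi^{-m}(\mathfrak g_J^+)^\perp}.$$
Let $X$ be regular semisimple and near zero. The facets $J'$ of the building for which $X\in\varpi^{-m}(\mathfrak g_{J'}^+)^\perp$ form a nonempty closed convex subcomplex, on which the centralizer of $X$ acts cocompactly. As in Kottwitz [Kt], the orbital integral of $f_m$ at $X$ is therefore the inverse volume of the centralizer if $X$ is elliptic, and zero otherwise.

Thus $f_m-f_{m+2}$ has vanishing regular orbital integrals near zero, and so vanishing nilpotent ones [HC]. But $\mu_{\mathcal O}(f_{m+2})=q^{\dim\mathcal O}\mu_{\mathcal O}(f_m)$. So $\mu_{\mathcal O}(f_m)=0$ for $\mathcal O\neq0$, and $D(f_m)=c_0f_m(0)$.

Up to a common sign, $f_m(0)$ is the formal degree of the Steinberg representation and $c_0=d(\Theta)/d(\mathrm{St})$ ([HC], [Rg]). Hence
$$d(\Theta)=D(f_m)=\sum_J(-1)^{\dim J}\frac{\theta_J(0)}{\mathrm{vol}(K_J)}=\sum_J\frac{(-1)^{\dim J}}{|W_J|}\sum_{w\in W_J}\frac{\mathrm{sgn}(w)\,a(w)}{\det(q-w\varphi)}.$$
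The last equality is Proposition 3(b).

Finally, every $\varphi$-class function $h$ on $W$ satisfies
$$\sum_J\frac{(-1)^{\dim J}}{|W_J|}\sum_{w\in W_J}h(w)=\frac1{|W|}\sum_{w\in W}\det(1-w\varphi)\,h(w).$$
To see this, divide the apartment by the translations in the affine Weyl group. The quotient is a compact torus, with cells indexed by the cosets of the Weyl groups of the faces. Compute the Lefschetz number of $w\varphi$ once on cells and once on cohomology, as in [Re]. This proves (4). $\square$

Let $\ell$ be a prime dividing $q-1$. Fix an embedding $\overline{\mathbb Q}\to\overline{\mathbb Q}_\ell$ and put $\mathfrak o=\overline{\mathbb Z}_\ell$.

**Lemma 2.** *Let $\pi$ be supercuspidal, and let $\ell$ be large in terms of the root system. Then $1/d(\pi)\in\mathfrak o$. If $t$ is regular, topologically unipotent, and contained in a proper Levi subgroup, then $\chi_\pi(t)\in\ell\mathfrak o$.*

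*Proof.* The representation $\pi$ is defined over $\overline{\mathbb Q}$ and has compactly supported coefficients, so it has an invariant admissible $\mathfrak o$-lattice $L$. Choose $v\in L$ and $v'$ in the dual lattice with $\langle v,v'\rangle=1$. Schur orthogonality gives
$$d(\pi)^{-1}=\int\langle gv,v'\rangle\langle g^{-1}v,v'\rangle\,dg .$$
This is a finite sum of elements of $\mathfrak o$ multiplied by powers of $p$.

Let $t\in M(F)$, where $MN$ is a proper parabolic subgroup. Let $\lambda$ be the sum of the coroots of the roots in $N$. It is a central $F$-cocharacter of $M$. For $\ell$ large, the group $Z=\lambda(\mu_\ell)\subset M(F)$ has order $\ell$ and fixes no nontrivial element of $N(F)$.

Choose an open pro-$p$ subgroup $K$, normalized by $t$ and $Z$, with $\chi_\pi(t)=\mathrm{tr}(t\mid L^K)$. By cuspidality there is a compact open subgroup $N_0\subset N(F)$, normalized by $Z$, whose averaging idempotent $e$ kills $L^K$. Then $L^K$ is a $Z$-equivariant direct summand of $(1-e)L$.

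Since $Z$ acts on the pro-$p$ group $N_0$ without fixed points, it permutes the nontrivial irreducible characters of $N_0$ freely. So $(1-e)L$ is an induced $\mathfrak o[Z]$-module, and $L^K$ is projective over the local ring $\mathfrak o[Z]$.

The element $t$ commutes with $Z$ and acts on $L^K$ with order a power of $p$. Each of its eigenspaces is therefore free over $\mathfrak o[Z]$, and has $\mathfrak o$-rank divisible by $\ell$. $\square$

*Proof of Theorem 2.* Take $\ell_0$ larger than $|W|$, than $2^l$, than the number of roots, and than the bound in Lemma 2. Character values at compact regular elements are algebraic integers, so $a(w)\in\mathfrak o$ by (2).

If $\det(1-w\varphi)=0$, then $w$ contributes nothing to (4). It contributes $0$ modulo $\ell$ to (3), by (2) and Lemma 2.

Otherwise $0<\det(1-w\varphi)\le2^l$. So $\det(q-w\varphi)$ is a unit congruent to $\det(1-w\varphi)$, and $w$ contributes congruent amounts to (3) and (4). $\square$

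## 5. Unramified base change

We keep $G$ simply connected. Let $n$ be a large prime, $E/F$ the unramified extension of degree $n$, and $\sigma$ its Frobenius. Fix a reduction map from the algebraic integers to $k=\overline{\mathbb F}_n$. Unlabelled congruences in Sections 5 and 6 refer to this map.

Since $n$ is prime to $r$, the standard parabolic subgroups and the faces $J$ are the same over $E$ and $F$. Moreover $|\bar G_J(\mathbb F_{q^n})|\equiv|\bar G_J(\mathbb F_q)|$. So for $n$ large, all compact subgroups of $G(E)$ have pro-order prime to $n$.

Below, $K$ denotes a $\sigma$-stable open subgroup of the pro-$p$ Iwahori subgroup of $G(E)$, and $e_K$ its idempotent. Each $\sigma$-stable coset of $K$ meets $G(F)$, and so $\mathrm{vol}(K)\equiv\mathrm{vol}(K^\sigma)$. Counting $\sigma$-orbits of cosets, we obtain
$$\int_{G(E)}f\equiv\int_{G(F)}f\tag{6}$$
for every $\sigma$-invariant test function with $n$-integral values.

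**Proposition 2.** *Let $\pi$ be an irreducible supercuspidal representation of $G(F)$. For every large prime $n$ there are a $\sigma$-invariant irreducible supercuspidal representation $\pi_E$ of $G(E)$ and a sign $\epsilon_\pi$ such that*
$$\mathrm{tr}\,\pi_E(f)\equiv\epsilon_\pi\,\mathrm{tr}\,\pi(f|G(F))$$
*for all $\sigma$-invariant $\mathbb Z[1/p]$-valued test functions $f$. In particular $\chi_{\pi_E}\equiv\epsilon_\pi\chi_\pi$ on the regular elements of $G(F)$.*

*Proof.* We use the Bernstein decomposition at banal primes [DHKM]. The category of smooth $k[G(E)]$-modules is a product of factors indexed by the inertial classes $\mathfrak s=[M,\rho]$ of characteristic zero. The factor $\mathfrak s$ has the finitely generated projective generator
$$\mathcal P=\mathrm{Ind}_{P(E)}^{G(E)}\,\mathrm{ind}_{M^0}^{M(E)}\tau .$$
Here $M^0$ is generated by the compact subgroups of $M(E)$, and $\tau$ is the reduction of an irreducible constituent of $\rho|M^0$. This reduction is irreducible and projective. Both $\tau$ and $\mathcal P$ lift to projective modules over the ring $\mathbb W$ of Witt vectors of $k$.

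The same holds over $F$. In particular the central idempotent $e_\pi$ acts on smooth $k[G(F)]$-modules, and it kills those induced from proper parabolic subgroups.

For a smooth $k[G(E)\rtimes\langle\sigma\rangle]$-module $V$, the Tate cohomology groups $\hat H^0(\sigma,V)$ and $\hat H^1(\sigma,V)$ are $G(F)$-modules. Call $V$ *negligible* if $e_\pi$ kills both. This property passes to direct sums and summands. If it holds for two terms of a short exact sequence, it holds for the third.

*Step 1. If $\sigma\mathfrak s=\mathfrak s$ and $M\ne G$, then every such $V$ in the factor $\mathfrak s$ is negligible.*

Take $M$ standard. The number of possible $\tau$ for $\mathfrak s$ is bounded independently of $n$, so $\sigma$ fixes $\tau$. An intertwining operator for the lift of $\tau$ gives an operator on the lift $\mathcal P_{\mathbb W}$ whose $n$th power is scalar. Conjugation by it is an automorphism of $\mathrm{End}(\mathcal P_{\mathbb W})$ of order dividing $n$.

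Let $\Lambda\subset M(F)$ be the lattice obtained by evaluating the central $F$-cocharacters of $M$ at $\varpi$. Our automorphism is $\mathbb W[\Lambda]$-linear. By the geometric lemma, $\mathrm{End}(\mathcal P_{\mathbb W})$ is a torsion free $\mathbb W[\Lambda]$-module of rank at most $|W|\,[M(E):M^0\Lambda]$. This is bounded independently of $n$, so it is less than $n-1$. The $n$th cyclotomic polynomial is irreducible over the fraction field of $\mathbb W[\Lambda]$, because $\mathbb W$ is unramified. Hence the automorphism is trivial.

Reduce to $k$ and rescale. We get an action of $\langle\sigma\rangle$ on $\mathcal P$ which commutes with $\mathcal E=\mathrm{End}(\mathcal P)$.

The module $\mathcal P$ is the space of sections of a sheaf on $P(E)\backslash G(E)$. Its Tate cohomology is computed on the fixed set $P(F)\backslash G(F)$ ([TV], Section 3), so it is parabolically induced. Thus $\mathcal P$ is negligible.

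Write $V=V_0\otimes_{\mathcal E}\mathcal P$, where $V_0=\mathrm{Hom}_{G(E)}(\mathcal P,V)$. The action of $\sigma$ on $V_0$ is $\mathcal E$-linear, and $(\sigma-1)^n=0$. Filtering by powers of $\sigma-1$, we may assume that this action is trivial.

The chain complex of the building, tensored with any smooth module, is a finite projective resolution of that module, since $n$ is prime to the pro-orders of the stabilizers. So $V_0$ has a finite projective resolution over $\mathcal E$. Consequently $V$ has a finite $\sigma$-equivariant resolution by summands of sums of copies of $\mathcal P$. Hence $V$ is negligible.

*Step 2. Construction of $\pi_E$.*

Let $\mathcal H=C_c^\infty(G(E),k)$. By (6), restriction of functions is an isomorphism of algebras
$$\hat H^0(\sigma,\mathcal H)\to C_c^\infty(G(F),k).$$
So $\mathcal H$ is not negligible. The factors of $\mathcal H$ moved by $\sigma$ contribute nothing to Tate cohomology. By Step 1 there is therefore a $\sigma$-invariant supercuspidal $\Pi$ with $e_\pi\hat H^0(\sigma,e_\Pi\mathcal H)\ne0$. Put $\pi_E=\Pi$.

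*Step 3. The congruence.*

Let $B$ be the space of $K$-fixed vectors in the reduction of $\Pi$. The algebra $\mathrm{End}_k(B)$ is a direct factor of $e_K\mathcal He_K$, which is a permutation module for $\sigma$. So $\mathrm{End}_k(B)$ is a sum of Jordan blocks of sizes $1$ and $n$.

The action of $\sigma$ on it is conjugation by a unipotent operator on $B$. For $a,b<n$, the tensor product of Jordan blocks of sizes $a$ and $b$ has only blocks of sizes $1$ and $n$ precisely when $a=b\in\{1,n-1\}$. Hence $B$ is the sum of a free module and $j$ blocks, all of size $1$ or all of size $n-1$. It follows that
$$\hat H^0(\sigma,\mathrm{End}_kB)\simeq M_j(k),\qquad\dim B\equiv\pm j .$$

This matrix algebra is a direct factor of the Hecke algebra of $G(F)$ of level $K^\sigma$. For $K$ small it is not killed by $e_\pi$, so it is the factor belonging to $\pi$. Comparing identity elements, we see that $e_\Pi*e_K$ restricts to $e_\pi*e_{K^\sigma}$. The same then holds for every $K$, on multiplying by $e_K$. Explicitly,
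$$d(\Pi)\,\mathrm{tr}\bigl(\Pi(g)\Pi(e_K)\bigr)\equiv d(\pi)\,\mathrm{tr}\bigl(\pi(g)\pi(e_{K^\sigma})\bigr)\qquad(g\in G(F)).$$

Take for $K$ a congruence subgroup, of level independent of $n$, with $j=\dim\pi^{K^\sigma}>0$. At $g=1$ we get $d(\Pi)\equiv\pm d(\pi)$, which is a unit for $n$ large. Cancel it, and apply (6). $\square$

## 6. Proof of Theorem 1

We need one more congruence, in the setting of Section 5. Assume also that $n$ does not divide $\prod_{j=1}^{2\dim G}(q^j-1)$.

**Lemma 3.** *Let $\Xi$ be an integral virtual character of $G(E)$. Suppose that on the elliptic set it is $\sigma$-invariant, and congruent to $0$ at the points of $G(F)$. Then $n$ divides $\langle\Xi,\Xi\rangle$.*

*Proof.* Let $T$ be an elliptic maximal $E$-torus. Put $\phi(t)=|\Delta(t)|\,\Xi(t)\,\Xi(t^{-1})$. Its values at regular points are $n$-integral. We claim that for every compact open $\Omega\subset T(E)$:

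(a) $\int_\Omega\phi$ is an $n$-integral algebraic number;

(b) $\int_\Omega\phi\equiv0$ if $T$ is defined over $F$ and $\sigma\Omega=\Omega$.

We argue by induction on the largest dimension of the centralizer of a point of $\Omega$.

For (a), partition $\Omega$ into cosets $s\exp L$, where each lattice $L$ is so small that the germ expansions at $s^{\pm1}$ hold. This is possible because, with $L$ running through the multiples of a fixed lattice, any two cosets are nested or disjoint. If $s$ is regular, then $\phi$ is constant on the coset, whose volume is an $n$-unit.

Suppose that $s$ is singular. Write $Y\mapsto Y'$ for the projection to the derived algebra of the centralizer of $s$, and $L'$ for the image of $L$. By the germ expansion, $\phi(s\exp Y)$ depends only on $Y'$ and is a sum of homogeneous functions of it. Let $I_i$ be the integral of $\phi$ over the shell
$$\{s\exp Y:\ Y\in L,\ Y'\in\varpi^{2i}L'\setminus\varpi^{2i+2}L'\}.$$
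The shells are compact and open, and their points have smaller centralizers than $s$. So the induction hypothesis applies to each $I_i$.

Put $Q=q^n$. Under $Y'\mapsto\varpi^2Y'$, the function $\hat\mu_{\mathcal O}$ is multiplied by $Q^{\dim\mathcal O}$ and $|\Delta|$ by $Q^{-2u}$, where $u\ge\dim\mathcal O$ is the number of roots of the centralizer. The volume is multiplied by $Q^{-2\,\mathrm{rank}\,L'}$. Hence $i\mapsto I_i$ is a combination of the sequences $Q^{-ji}$ with $1\le j\le2\dim G$. Therefore
$$\prod_{j=1}^{2\dim G}(1-Q^{-j})\cdot\sum_{i\ge0}I_i$$
is a finite $\mathbb Z[1/p]$-combination of the $I_i$. The product is an $n$-unit because $Q\equiv q$. This proves (a).

For (b), cover $\Omega\cap T(F)$ by disjoint $\sigma$-stable cosets as above, with centers $s\in T(F)$. The rest of $\Omega$ carries a free action of $\sigma$, so it is a disjoint union of the $n$ translates of a compact open set. By (a) it contributes $0$. A coset with regular center contributes $0$ by hypothesis. A coset with singular center contributes $0$ by the argument above, since its shells are $\sigma$-stable.

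The classes of tori moved by $\sigma$ contribute $0$ to $\langle\Xi,\Xi\rangle$, by (a). Suppose that $\sigma$ fixes the class of $T$. The normalizer of $T$ in $G(E)\rtimes\langle\sigma\rangle$ is an extension of $\langle\sigma\rangle$ by a compact group of pro-order prime to $n$. So it contains an element $g\sigma$ of order $n$. Since $H^1(F,G)$ is trivial, $g\sigma$ is conjugate to $\sigma$. Thus we may take $T$ to be defined over $F$, and (b) applies. $\square$

*Proof of Theorem 1.* We first reduce to $G_{sc}$. The pullback of $\pi$ to $G_{sc}(F)$ is a finite sum of supercuspidal representations which are conjugate under $G(F)$, and so have the same stable average. Stable averaging commutes with pullback, because the classes within a stable class of $G$ are indexed by a quotient group of $H^1(F,T_{sc})$. Pullback also preserves $\mathrm{Wh}$. So assume that $G$ is simply connected.

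Write $\Theta=\sum a_\rho\chi_\rho$. It is stable by [A2]. By Lemma 1, $a_\rho=\langle\chi_\pi^{st},\chi_\rho\rangle$ lies in $A^{-1}\mathbb Z$. Put $c=\sum|a_\rho|$. Take a prime $n>A^2(1+c)^2$ which is large enough for Lemma 3, and for Proposition 2 applied to $\pi$ and to each $\rho$. Assume also that $n>\ell_0$. Put
$$\Theta_E=\sum a_\rho\epsilon_\rho\chi_{\rho_E}.$$

By Lemma 1 over $E$, with the same $A$, there is an integral virtual character $\Xi$ whose elliptic restriction is
$$A(\epsilon_\pi\chi_{\pi_E}^{st}-\Theta_E).$$
This restriction is $\sigma$-invariant.

Let $g\in G(F)$ be elliptic, with centralizer $T$. Since $n$ is prime to the degree of the splitting field of $T$, restriction $H^1(F,T)\to H^1(E,T)$ is injective. By Tate–Nakayama duality the two groups have the same order. So representatives of the classes in the stable class of $g$ over $F$ also serve over $E$. Proposition 2 now gives
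$$\Xi(g)\equiv A(\chi_\pi^{st}(g)-\Theta(g))=0 .$$

By Lemma 3, $n$ divides the integer $\langle\Xi,\Xi\rangle$. But $0\le\langle\Xi,\Xi\rangle\le A^2(1+c)^2<n$. Hence $\Xi$ vanishes on the elliptic set; that is,
$$\Theta_E=\epsilon_\pi\chi_{\pi_E}^{st}$$
there. So $\Theta_E$ is stable. Stable averaging preserves each degree of homogeneity in the germ expansion at the identity, and it fixes the constant term. Therefore $d(\Theta_E)=\epsilon_\pi d(\pi_E)$.

Let $\ell$ be a prime factor of $(q^n-1)/(q-1)$. Since $n\nmid q-1$, the order of $q$ modulo $\ell$ is $n$. Thus $\ell>n>\ell_0$, and Theorem 2 over $E$ gives
$$\mathrm{Wh}(\Theta_E)\equiv\epsilon_\pi d(\pi_E)\not\equiv0\pmod\ell .$$
So $A\,\mathrm{Wh}(\Theta_E)$ is a nonzero integer. By the uniqueness of Whittaker models its absolute value is at most $Ac<n$. Hence it is also nonzero modulo $n$.

Take $m$ large for both $\Theta$ and $\Theta_E$. By (1) and (5) over $E$, we have $b_m(\Theta_E)\not\equiv0$.

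The functional $b_m$ is the trace against the function supported on $K=\exp(\varpi^m\mathfrak g_{J_0})$ and given there by
$$\exp\varpi^mY\longmapsto\mathrm{vol}(K)^{-1}\sum_{X\text{ regular nilpotent}}\psi_F(-X(Y)).$$
The set of $X$ is invariant under scaling. So the sum is an integer, and it does not depend on the additive character. The corresponding function over $E$ is $\sigma$-invariant. Counting $\sigma$-orbits of $X$ shows that its restriction to $G(F)$ is congruent to the function over $F$.

Proposition 2 therefore gives $b_m(\Theta)\equiv b_m(\Theta_E)\not\equiv0$. By (1), $\mathrm{Wh}(\Theta)\ne0$. $\square$

## 7. Appendix. Green functions on finite Lie algebras

The identities below belong to the theory of Springer [Sp]; for the norm computation compare [DL]. We include proofs because we need them in bad characteristic.

Let $H$ be a connected reductive group over $\mathbb F_q$, with Lie algebra $\mathfrak h$, rank $l$, Weyl group $W$, Frobenius $\varphi$, and $\nu$ positive roots. Let $S_w$ be a maximal torus of type $w$. Write $|H|$ and $|S_w|=\det(q-w\varphi)$ for the numbers of rational points. Assume that each $\mathrm{Lie}\,S_w$ has a rational point $t_w$ on which no root vanishes.

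Call $X\in\mathfrak h^*$ *nilpotent* if it vanishes on the Lie algebra of a Borel subgroup. Call it *regular nilpotent* if in addition it is nonzero on each negative simple root space. In the regular case the Borel subgroup is unique, by the Bruhat decomposition.

**Proposition 3.** *Let $D$ be an invariant function on $\mathfrak h^*(\mathbb F_q)$ supported on nilpotent elements. Put $\theta(Y)=\sum_XD(X)\psi_F(X(Y))$. Then:*

(a) *$\theta(t_w)$ does not depend on the choice of $t_w$;*

(b) $\displaystyle\theta(0)=\frac{q^{-\nu}}{|W|}\sum_w\mathrm{sgn}(w)\frac{|H|}{|S_w|}\theta(t_w)$;

(c) *if $H$ is semisimple,* $\displaystyle\sum_{X\text{ regular nilpotent}}D(X)=\frac{|H|\,q^{-\nu-l}}{|W|}\sum_w\mathrm{sgn}(w)\theta(t_w)$.

*Proof.* Let $\tilde{\mathfrak h}=\{(Y,B):Y\in\mathrm{Lie}\,B\}$, where $B$ runs over the Borel subgroups. Let $\mathfrak s$ be the abstract Cartan subalgebra. Let $\mathcal K$ be the direct image of the constant sheaf under $\tilde{\mathfrak h}\to\mathfrak h\times\mathfrak s$.

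The fibre product $\tilde{\mathfrak h}\times_{\mathfrak h}\tilde{\mathfrak h}$ is a union of $|W|$ irreducible pieces of dimension $\dim H$. By our assumption each piece contains points with $Y$ regular semisimple. Thus $\tilde{\mathfrak h}\to\mathfrak h$ is small. Over the regular semisimple locus it is a $W$-torsor. So $\mathcal K$ is an intermediate extension from that locus, and is $W$-equivariant.

For $t\in\mathfrak s$ fixed by $w\varphi$, let $\kappa_{w,t}(Y)$ be the trace of $w\varphi$ on $\mathcal K_{(Y,t)}$.

Suppose that a nilpotent $X$ vanishes on the Lie algebra of the unipotent radical of $B$. Then it vanishes on $\mathrm{Lie}\,B$. Indeed its toral component has a closed orbit, which lies in the orbit closure of $X$, and the only such orbit is $\{0\}$. It follows that the Fourier transform of $\mathcal K$ in the variable $Y$ is constant along $\{X\}\times\mathfrak s$. As $\mathfrak s$ is connected,
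$$g_w(X):=\sum_Y\kappa_{w,t}(Y)\psi_F(X(Y))$$
is independent of $t$, for nilpotent $X$. We extend $g_w$ by zero.

The fibre of $\tilde{\mathfrak h}$ over $t_w\in\mathfrak s$, with its twisted Frobenius, is $H/S_w$. Hence for every $t$,
$$\sum_Y\theta(Y)\kappa_{w,t}(Y)=\sum_XD(X)g_w(X)=\frac{|H|}{|S_w|}\theta(t_w).\tag{7}$$
This proves (a). Using $t_w$ and $-t_w$, we also see that $g_w$ is real and even.

The restriction of $\mathcal K$ to $t=0$ is the Springer sheaf. It is the direct image under a semismall map, and its endomorphism algebra has dimension $|W|$. Its stalk at $0$ is the cohomology of the flag variety. This is the regular representation of $W$, with the sign character in degree $2\nu$. So the endomorphism algebra is the group algebra of $W$. The sign part is then a simple perverse sheaf up to shift, and it must be the skyscraper at $0$. Therefore
$$\frac1{|W|}\sum_w\mathrm{sgn}(w)\kappa_{w,0}=q^\nu\,\mathbf 1_{\{0\}}.$$
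With (7) this proves (b).

For (c), let $\mathcal S$ be the direct image of the constant sheaf under $\tilde{\mathfrak h}\to\mathfrak h$. Its Fourier transform is supported on the nilpotent elements. The trace of $v\varphi$ on $\mathcal S$ is $f_v=\sum_t\kappa_{v,t}$, whose Fourier transform is thus $q^lg_v$. By Fourier inversion, the function $\theta$ attached to $D=g_v$ is $q^{2\nu}f_v$. So (7) gives
$$\sum_Xg_v(X)g_w(X)=q^{2\nu}\frac{|H|}{|S_w|}\,\#\{u\in W:uv\varphi(u)^{-1}=w\}.\tag{8}$$

At a regular nilpotent $X$, the Fourier transform of $\mathcal S$ has a stalk of dimension one. The invariants in $\mathcal S$ of a simple reflection form the direct image from $\{(Y,P):Y\in\mathrm{Lie}\,P\}$, where $P$ runs over the corresponding parabolic subgroups of semisimple rank one. Since $X$ vanishes on no such $\mathrm{Lie}\,P$, the Fourier transform of these invariants vanishes at $X$. So $W$ acts on the stalk by the sign character, and
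$$g_w(X)=\mathrm{sgn}(w)\,q^\nu .$$

Put $h=|W|^{-1}\sum_w\mathrm{sgn}(w)|S_w|\,g_w$. As $H$ is semisimple, the mean of $|S_w|$ over $W$ is $q^l$. Hence $h=q^{\nu+l}$ on the regular nilpotent elements, and (8) gives
$$\sum_Xh(X)^2=q^{2\nu+l}|H|.$$

There are $|H|/(q^\nu|S_1|)$ rational Borel subgroups, and each accounts for $q^{\nu-l}|S_1|$ regular nilpotent elements. So there are $q^{-l}|H|$ such elements, and they already contribute the whole of $\sum h^2$. Thus $h$ vanishes elsewhere. Pairing $h$ with $D$ and using (7) proves (c). $\square$
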